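\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{assn}{Assumption}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\title{Large deviations for the eigenvalues of\\ correlated Gaussian matrices and tensors}
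\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, on the exponential scale, the mean density of eigenvalues of a symmetric Gaussian tensor of any order $p\ge2$ whose covariance is comparable to the isotropic one and otherwise arbitrary. No independence, decay of correlations, block structure or invariance is assumed. The exponent solves a variational problem over Gaussian laws for the eigenvector.

For matrices, this gives the large-deviation rate for an eigenvalue at any location, beyond an edge or inside a gap. Degenerate covariances are then allowed, which covers $Z^T\Gamma Z$ with indefinite $\Gamma$ and arbitrarily correlated Gaussian data. For $p\ge3$, it gives the annealed complexity of spherical spin glasses with arbitrarily correlated couplings, and the exact upper-tail rate of their maximum beyond an explicit threshold. The main tool is a general principle: the Gaussian variational bound on the free energy of a bounded polynomial on the sphere is sharp whenever its third derivative has Frobenius norm $o(N)$.
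\end{abstract}

\noindent\emph{Keywords and phrases:} Large deviations, correlated random matrices, sample covariance matrices, random tensors, Kac--Rice formula, mean-field approximation

\tableofcontents

\section{Introduction}

\subsection{Our results.}

This paper concerns the eigenvalues of a symmetric Gaussian tensor
\begin{equation}\label{eq:model}
T=T_0+\sum_i g_iT_i
\end{equation}
of order $p\ge2$ on $\R^N$. The $T_i$ are deterministic and the $g_i$ are independent standard Gaussians. A number $\lambda$ is an \emph{eigenvalue} if $Tv^{p-1}=\lambda v$ for some unit vector $v$. For $p=2$ this is the usual notion. In general the eigenvalues are the critical values of the polynomial $v\mapsto Tv^p$ on the sphere. Informally, we find an explicit function $\Theta_N$ such that
\[
\E\,\#\{\text{eigenvalues}\approx x\}\approx\exp(N\Theta_N(x))\qquad\text{for every }x\in\R .
\]
Our hypotheses only bound the sizes of the mean and of the covariance.

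The starting point is the theorem of Husson and McKenna \cite{HM} on the largest eigenvalue of $\frac1nZ^T\Gamma Z$, where $Z$ has i.i.d.\ entries. Its proof, like those of the related results recalled below, needs the model to see a unit vector through only a few numbers, such as its norm or the Gram matrix of its blocks. The same restriction appears in computations of landscape complexity. We remove it in both settings, for Gaussian models.
\begin{itemize}
\item For $p=2$, the function $-\Theta_N$ is the rate for the appearance of an eigenvalue, wherever it appears (Theorem \ref{thm:matrix}). This extends to degenerate covariances, and so to generalized sample covariance matrices with correlated data (Corollaries \ref{cor:degenerate} and \ref{cor:covariance}).
\item For $p\ge3$, the function $\Theta_N$ is the annealed complexity. It also gives the exact rate for $\{\lambda_{\max}\ge x\}$ once $x$ exceeds $p-1$ times the typical norm of $T$ (Theorem \ref{thm:tensor}).
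\end{itemize}

The Kac--Rice formula writes the mean density as an integral over the sphere. Without symmetry this integral does not reduce to a bounded number of variables, and the difficulty is to evaluate it. We prove that, after revealing $o(N)$ bits of information, \emph{any} random unit vector satisfies Wick's formula for a large class of polynomials. The integral is then given by an optimization over Gaussian laws (Theorem \ref{thm:gvp}).

The results have three limitations. They concern Gaussian models only. For $p\ge3$ and $x$ below the threshold just mentioned, we obtain only an upper bound on the tail probability. Finally, $\Theta_N$ need not converge, since nothing relates the models at different $N$.

\subsection{Previous results on large deviations for random matrices.}

The rate function for the largest eigenvalue of the GOE is due to Ben Arous, Dembo and Guionnet \cite{BDG}. Tilting by spherical integrals was introduced in \cite{GH,GM}. It has since been applied to deformed Wigner matrices \cite{McK21}, generalized sample covariance matrices \cite{Mai,HM}, variance profiles \cite{Hus,DGH} and general sub-Gaussian Wigner matrices \cite{CDG}.

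The closest results to ours are those of Guionnet, Husson and Reker. They treat Gaussian Kronecker matrices with a fixed number of blocks \cite{GHR25}, and the spectrum of a polynomial in independent GOE or GUE matrices \cite{GHR26}. Their rate functions optimize over a profile of the eigenvector, which is a matrix of fixed size. The pair $(m,M)$ below replaces this profile when there are no blocks. Our passage to $Z^T\Gamma Z$ by linearization follows \cite{GHR26}.

For arbitrary correlations the \emph{typical} spectrum is well understood, through the matrix Dyson equation \cite{HRS,AEK} and through intrinsic freeness \cite{BBvH}.

\subsection{Previous results on random landscapes and mean-field approximation.}

The annealed complexity of isotropic landscapes was computed in \cite{Fyo04,ABC}; see \cite{Sub} for the second moment and \cite{HS} for the upper tail of the maximum. Later works allow finitely many spikes \cite{BMMN,Pic}, several species \cite{McK24}, or non-invariant Hessians \cite{BBM22,BBM24}. In each of them the Kac--Rice integral reduces to one of bounded dimension. Our treatment of the determinant follows the strategy of \cite{BBM22}. Kac--Rice formulas for the eigenpairs of matrices are developed in \cite{Fyo25}.

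Nonlinear large deviations \cite{CD,Eld18,Aug} identify Hamiltonians with a gradient of low complexity, for which one may optimize over shifts or over product measures. Our integrands are not of this type: their Hessians have full rank, and the covariance must be optimized as well. Decomposing a measure by means of a weak Gaussian observation is an idea of Eldan \cite{Eld20}; see also \cite{EM}. There it controls covariances. Here we use it to identify all higher moments.

\subsection{Organization.}

Section \ref{sec:results} contains the statements. Section \ref{sec:main} derives the main theorem from the variational principle, which is proved in Section \ref{sec:gvp}. Section \ref{sec:prob} passes from mean densities to probabilities.

\subsection{Notation.}

We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|_F$, $\|\cdot\|_\op$, $\|\cdot\|_*$ for the Frobenius, operator and trace norms. If $T$ is a symmetric $p$-tensor, then $Tv^k$ is the $(p-k)$-tensor obtained by contracting $k$ indices with $v$. We set
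\[
\lambda_{\max}(T)=\max_{|v|=1}Tv^p,\qquad \|T\|=\max_{|v|=1}|Tv^p| .
\]
By Banach's theorem, $\|T\|$ is also the maximum of $\ip{T,v_1\otimes\dots\otimes v_p}$ over unit vectors $v_j$.

The uniform probability measure on the unit sphere is $\sigma$, and $\hat\xi=\xi/|\xi|$. Relative entropy is $D(\cdot|\cdot)$ and mutual information is $I(\cdot\,;\cdot)$. Constants $C$ and errors $o(1)$ may depend on fixed parameters, such as $p,c,K,R$ below. They are uniform in the tensor, in $|x|\le R$, and in $v$, $m$ and $M$.

\section{Results}\label{sec:results}

\subsection{Set-up.}

Fix $p\ge2$ and $0<c\le K$, and let $T$ be as in \eqref{eq:model}.

\begin{assn}\label{a:upper}
We have $\|T_0v\|_F\le K$ for all unit vectors $v$, and $\Var\ip{T,B}\le\frac KN\|B\|_F^2$ for all symmetric $p$-tensors $B$.
\end{assn}

\begin{assn}\label{a:lower}
We have $\Var\ip{T,B}\ge\frac cN\|B\|_F^2$ for all symmetric $p$-tensors $B$.
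\end{assn}

For $p=2$ the condition on the mean says that $\|T_0\|_\op\le K$. The \emph{isotropic} tensor $W$ is centered with $\Var\ip{W,B}=\|B\|_F^2/N$. It defines the pure spherical $p$-spin model, and $\sqrt2\,W$ is a GOE matrix when $p=2$. Under Assumption \ref{a:lower}, $T$ is distributed as the sum of $\sqrt c\,W$ and an independent Gaussian tensor.

Under both assumptions, the mean number of eigenpairs $(v,\lambda)$ with $\lambda\in J$ equals $\int_J\rho_N(x)\,dx$, for a density $\rho_N$ given by \eqref{eq:KR} below. For $v\in\R^N$ and $N\times N$ matrices $B$, define
\begin{gather*}
r_x(v)=T_0v^{p-1}-xv,\qquad \Lambda(v)=N\sum_i(T_iv^{p-1})(T_iv^{p-1})^T,\\
A(v)=(p-1)T_0v^{p-2},\qquad \cS_v(B)=(p-1)^2\sum_i(T_iv^{p-2})\,B\,(T_iv^{p-2}).
\end{gather*}
Thus $Tv^{p-1}-xv$ has mean $r_x(v)$ and covariance $\Lambda(v)/N$. The matrix $(p-1)Tv^{p-2}$ has mean $A(v)$ and self-energy $\cS_v$.

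The symmetrization of $v_1\otimes\dots\otimes v_p$ has squared norm equal to the permanent of the Gram matrix divided by $p!$. This is at least $\prod_j|v_j|^2/p!$ by Marcus's inequality \cite{Mar}. Hence, with $c_0=c/p!$, for unit $v$ and $B\ge0$,
\begin{equation}\label{eq:flat}
c_0I\le\Lambda(v)\le KI,\qquad \|A(v)\|_\op+\|\cS_v(I)\|_\op\le C,\qquad \cS_v(B)\ge c_0\frac{\tr B}{N}\,I .
\end{equation}

\subsection{The Dyson equation and the rate function.}

Let $A$ be symmetric, and let $\cS(B)=\sum_jA_jBA_j$ with symmetric $A_j$. For $\im z>0$, the Dyson equation
\[
G^{-1}=z-A-\cS(G)
\]
has a unique solution with $\im G<0$. Moreover $\frac1N\tr G=\int\frac{\mu(dt)}{z-t}$ for a probability measure $\mu=\mu[A,\cS]$ supported in $\{|t|\le\|A\|_\op+2\|\cS(I)\|_\op^{1/2}\}$; see \cite{HRS,AEK}. Expanding at $z=\infty$ shows that the $k$th moment of $\mu$ is $\frac1N\tr Q_k$, where
\begin{equation}\label{eq:moments}
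Q_0=I,\qquad Q_k=AQ_{k-1}+\sum_{j=0}^{k-2}\cS(Q_j)Q_{k-2-j}.
\end{equation}
If $\cS$ satisfies the last bound in \eqref{eq:flat}, then $\mu$ has density at most $c_0^{-1/2}$. Indeed, with $s=\frac1N\tr G$, the equation gives $-\im G\ge c_0(-\im s)G^*G$, and taking traces yields $c_0|s|^2\le1$.

\begin{defn}
Let $\cG_N$ be the set of pairs $(m,M)$, where $m\in\R^N$ and $M$ is a symmetric matrix, such that
\[
0<M\le(\log N)I,\qquad |m|^2+\tfrac1N\tr M=1 .
\]
Given such a pair, let $\xi$ be Gaussian with mean $m$ and covariance $M/N$. Set
\[
\bar\Lambda=\E\Lambda(\xi),\qquad\bar\mu=\mu\big[\E A(\xi),\,\E\cS_\xi\big],\qquad
\cE_x=\sup_{b}\ \E\Big[\ip{b(\xi),r_x(\xi)}-\tfrac12\ip{b(\xi),\Lambda(\xi)b(\xi)}\Big],
\]
where $b$ ranges over the affine maps $\R^N\to\R^N$. Finally, define
\begin{equation}\label{eq:theta}
\Theta_N(x)=\frac12+\sup_{(m,M)\in\cG_N}\left\{\frac1{2N}\log\frac{\det M}{\det\bar\Lambda}-\cE_x+\int\log|t-x|\,\bar\mu(dt)\right\}.
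\end{equation}
\end{defn}

Every expectation here is that of a polynomial in $\xi$, so it is explicit by Wick's formula, and $\cE_x$ is the value of a concave quadratic program. One should think of $m$ as the part of the eigenvector pinned to a deterministic direction, and of $M$ as describing its random part. For $p=2$, write $\cS(B)=\sum_iT_iBT_i$. Then $\bar\Lambda=\cS(M+Nmm^T)$, and $\bar\mu=\mu[T_0,\cS]$ is the usual density of states.

\subsection{Main result.}

\begin{thm}[Main theorem]\label{thm:main}
Under Assumptions \ref{a:upper} and \ref{a:lower}, for every $R>0$,
\[
\lim_{N\to\infty}\ \sup_{|x|\le R}\Big|\frac1N\log\rho_N(x)-\Theta_N(x)\Big|=0 .
\]
For large $N$, the functions $\Theta_N$ are uniformly bounded and equicontinuous on $[-R,R]$, and $\Theta_N(x)\le C-x^2/C$ on $\R$. In particular, uniformly over closed intervals $J\subset[-R,R]$ of length bounded below,
\begin{equation}\label{eq:count}
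\frac1N\log\E\,\#\{\text{eigenpairs }(v,\lambda):\lambda\in J\}=\max_J\Theta_N+o(1).
\end{equation}
\end{thm}

\begin{rem}
For $T=W$ the supremum is asymptotically attained at $(m,M)=(0,I)$, and
\[
\Theta_N(x)\to\frac{1+\log p}2-\frac{x^2}2+\int\log|t-x|\,\mu_p(dt),
\]
where $\mu_p$ is the semicircle law of variance $(p-1)/p$. This is the formula of \cite{ABC} for $p\ge3$, and that of \cite{BDG} for $p=2$.
\end{rem}

\subsection{Large deviations for matrices.}

\begin{thm}\label{thm:matrix}
Let $p=2$. Under Assumptions \ref{a:upper} and \ref{a:lower}, for every compact interval $J$ of positive length,
\[
\frac1N\log\P(\spec T\cap J\ne\emptyset)=\max_J\Theta_N+o(1).
\]
\end{thm}

By the Arzel\`a--Ascoli theorem, $-\Theta_N$ converges locally uniformly along subsequences. Along any such subsequence, the limit is a rate function for the spectrum in the sense of \cite{GHR26}.

For matrices, Assumption \ref{a:lower} can be dropped. Given a sequence $X$ of symmetric $N\times N$ random matrices, define the local exponent
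\[
\overline\theta_X(x)=\lim_{\delta\downarrow0}\limsup_{N\to\infty}\frac1N\log\P(\dist(x,\spec X)\le\delta),
\]
and define $\underline\theta_X$ in the same way with $\liminf$.

\begin{cor}\label{cor:degenerate}
Let $p=2$, and suppose only Assumption \ref{a:upper}. Let $\Theta_N^\delta$ be the function \eqref{eq:theta} for $T+\delta^2W$, with $W$ independent of $T$. Then for every $x\in\R$,
\[
\overline\theta_T(x)=\lim_{\delta\downarrow0}\limsup_{N\to\infty}\max_{|y-x|\le\delta}\Theta^\delta_N(y),\qquad
\underline\theta_T(x)=\lim_{\delta\downarrow0}\liminf_{N\to\infty}\max_{|y-x|\le\delta}\Theta^\delta_N(y).
\]
\end{cor}

This includes complex Hermitian matrices, through their real representation. It also includes the Gaussian model of \cite{HM}, now with arbitrary correlations and at any location.

\begin{cor}\label{cor:covariance}
Let $Z$ be an $n\times N$ Gaussian matrix with $n/N\to\alpha\in(0,\infty)$. Suppose that $\|\E Z\|_\op\le K\sqrt N$ and that $\Var\ip{Z,B}\le K\|B\|_F^2$ for all $B$. Let $\Gamma$ be symmetric with $\|\Gamma\|_\op\le K$, and write $\Gamma=|\Gamma|^{1/2}\Xi\,|\Gamma|^{1/2}$ with $\Xi$ symmetric and $\Xi^2=I$. Set
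\[
H=\frac1nZ^T\Gamma Z,\qquad U=\frac{|\Gamma|^{1/2}Z}{\sqrt n},\qquad L_x=\begin{pmatrix}-xI&U^T\\U&-\Xi\end{pmatrix}.
\]
Then $L_x$ satisfies Assumption \ref{a:upper} in dimension $N+n$, so Corollary \ref{cor:degenerate} applies to it, and
\[
\overline\theta_H(x)=(1+\alpha)\,\overline\theta_{L_x}(0),\qquad\underline\theta_H(x)=(1+\alpha)\,\underline\theta_{L_x}(0).
\]
\end{cor}

When $Z$ has i.i.d.\ entries and $x$ lies above the spectrum, the formula of \cite{Mai,HM} is more explicit than ours, and we do not rederive it.

\subsection{Large deviations for tensors.}

A tensor of order $p\ge3$ can have exponentially many eigenvalues, so a first moment need not give the right probability. In the far tail it does.

\begin{thm}\label{thm:tensor}
Let $p\ge3$, and suppose Assumptions \ref{a:upper} and \ref{a:lower}. Uniformly for $|x|\le R$,
\[
\frac1N\log\P(\lambda_{\max}(T)\ge x)\le\sup_{y\ge x}\Theta_N(y)+o(1).
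\]
For every $\eps>0$, equality holds uniformly for $(p-1)\E\|T\|+\eps\le x\le R$.
\end{thm}

\subsection{A Gaussian variational principle.}

The results above rest on the following statement, which involves no random tensor.

\begin{thm}\label{thm:gvp}
Fix $q\in\mathbb N$, $K>0$ and positive numbers $\kappa_N\to0$. Uniformly over polynomials $F$ on $\R^N$ of degree at most $q$ such that
\[
\sup_{|v|\le1}|F(v)|\le K,\qquad\sup_{|v|\le1}\|\nabla^3F(v)\|_F\le\kappa_NN,
\]
we have
\[
\frac1N\log\int e^{NF}d\sigma=\sup_{(m,M)\in\cG_N}\Big\{\E F(\xi)+\frac1{2N}\log\det M\Big\}+o(1).
\]
The same holds with $F(\hat\xi)$ in place of $F(\xi)$.
\end{thm}

\begin{rem}
The bound $o(N)$ cannot be relaxed to $O(N)$. Take $F(v)=\beta Wv^3$ with $\beta$ small and $W$ typical. The left side tends to $\beta^2/2$ \cite{Tal}. On the other hand,
\[
|\E F(\xi)|\le C\beta\big(|m|^2+\|M-I\|_*^2/N^2\big)+o(1),
\]
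and $-\frac1{2N}\log\det M$ is at least a constant multiple of the bracket. So the right side tends to $0$.
\end{rem}

\section{Proof of the main theorem}\label{sec:main}

\subsection{Outline of the proof.}

For a unit vector $v$, let $\P_{v,x}$ be the law of $T$ given $Tv^{p-1}=xv$. Let $Y$ be the compression of $(p-1)Tv^{p-2}-x$ to $v^\perp$. The eigenvectors of $T$ are the critical points of $Tv^p/p$ on the sphere, and $Y$ is the Riemannian Hessian at a critical point with eigenvalue $x$. The law of $T$ is nondegenerate, so the Kac--Rice formula \cite[Theorem 6.4]{AW} gives
\begin{equation}\label{eq:KR}
\E\sum_{(v,\lambda)}h(T,v,\lambda)=a_N\iint\frac{e^{-\frac N2\ip{r_x(v),\Lambda(v)^{-1}r_x(v)}}}{\det\Lambda(v)^{1/2}}\ \E_{v,x}\big[h(T,v,x)\,|\det Y|\big]\,\sigma(dv)\,dx .
\end{equation}
The sum is over eigenpairs. The constant $a_N$ is $(N/2\pi)^{N/2}$ times the area of the sphere, so $a_N=e^{N/2+O(\log N)}$. Both sides are integrals of $h$ against a measure, so the formula extends from continuous weights to all Borel $h\ge0$.

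Put $\mu_v=\mu[A(v),\cS_v]$ and $\cL_x(v)=\int\log|t-x|\,\mu_v(dt)$, and define
\[
\Psi_x(v)=-\frac12\ip{r_x(v),\Lambda(v)^{-1}r_x(v)}-\frac1{2N}\log\det\Lambda(v)+\cL_x(v).
\]
We need three lemmas.

\begin{lem}[The determinant]\label{lem:det}
Let $\eps>0$. For large $N$, all unit $v$ and all $|x|\le R$:
\begin{enumerate}
\item[(a)] $\P_{v,x}$ is the law of $T+S$, where $T$ is unconditioned and $S$ is a random symmetric tensor with $\E\|S\|_F^2\le C$.
\item[(b)] $\E_{v,x}|\det Y|\le e^{N(\cL_x(v)+\eps)}$.
\item[(c)] With $\P_{v,x}$-probability at least $1-\eps$, we have $|\det Y|\ge e^{N(\cL_x(v)-\eps)}$ and $\|Y^{-1}\|_\op\le N^2$.
\end{enumerate}
\end{lem}

\begin{lem}[Polynomial approximation]\label{lem:poly}
For every $\eps>0$ and $|x|\le R$ there is a polynomial $F$ of degree at most $C_\eps$ with $|F-\Psi_x|\le\eps$ on the unit sphere. It satisfies $|F|\le C_\eps$ and $\|\nabla^3F\|_F\le C_\eps\sqrt N$ on the unit ball.
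\end{lem}

\begin{lem}[Gaussian averages]\label{lem:average}
Uniformly in $(m,M)\in\cG_N$ and $|x|\le R$,
\begin{gather*}
\tfrac1N\E\log\det\Lambda(\hat\xi)=\tfrac1N\log\det\bar\Lambda+o(1),\qquad
\E\cL_x(\hat\xi)=\int\log|t-x|\,\bar\mu(dt)+o(1),\\
\tfrac12\E\ip{r_x(\hat\xi),\Lambda(\hat\xi)^{-1}r_x(\hat\xi)}=\cE_x+o(1).
\end{gather*}
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:KR} and Lemma \ref{lem:det},
\begin{equation}\label{eq:rho}
\frac1N\log\rho_N(x)=\frac12+\frac1N\log\int e^{N\Psi_x}d\sigma+o(1).
\end{equation}
Apply Theorem \ref{thm:gvp} to the polynomial of Lemma \ref{lem:poly}, and then let $\eps\downarrow0$. This gives
\[
\frac1N\log\int e^{N\Psi_x}d\sigma=\sup_{\cG_N}\Big\{\E\Psi_x(\hat\xi)+\frac1{2N}\log\det M\Big\}+o(1).
\]
By Lemma \ref{lem:average}, the right side is $\Theta_N(x)-\frac12+o(1)$.

It remains to check the properties of $\Theta_N$. Since $\E|\xi|^2=1$, all moments of $|\xi|$ are bounded and its even moments are at least $1$. By homogeneity, the bounds \eqref{eq:flat} pass to $\bar\Lambda$, $\E A(\xi)$ and $\E\cS_\xi$, with larger upper constants. So $\bar\mu$ has bounded density and bounded support, and its logarithmic potential is locally bounded and equicontinuous in $x$. The function $x\mapsto\cE_x$ is convex, and it is locally bounded by Lemma \ref{lem:average}. Hence it is uniformly Lipschitz on $[-R,R]$.

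We have $\log\det M\le0$, with equality at $(0,I)$. The local boundedness and equicontinuity of $\Theta_N$ follow, and they imply \eqref{eq:count}. Finally, the choice $b(\xi)=-t\xi$ gives $\cE_x\ge tx-C|t|-Ct^2$ for all $t\in\R$, whence $\Theta_N(x)\le C-x^2/C$.
\end{proof}

\subsection{The determinant.}

\begin{proof}[Proof of Lemma \ref{lem:det}]
Write $r=r_x(v)$ and $\Phi g=\sum_ig_iT_iv^{p-1}$, so that $\Phi\Phi^T=\Lambda(v)/N$. The vector
\[
g'=g-\Phi^T(\Phi\Phi^T)^{-1}(\Phi g+r)
\]
has the law of $g$ given $\Phi g=-r$. It is a $1$-Lipschitz function of $g$, and
\[
\E|g'-g|^2=N+N\ip{r,\Lambda(v)^{-1}r}\le CN .
\]
By Assumption \ref{a:upper}, the map $g\mapsto\sum_ig_iT_i$ has norm at most $\sqrt{K/N}$. This proves (a), with $S=\sum_i(g_i'-g_i)T_i$.

Next write $T=T'+\sqrt c\,W$ with $T'$ independent of $W$. The compression of $Wv^{p-2}$ to $v^\perp$ is a GOE matrix with entry variances of order $1/N$, and it is independent of $(T',Wv^{p-1})$. So under $\P_{v,x}$ the matrix $Y$ still has an independent GOE summand. The Wegner estimate \cite[Theorem 1]{APSSS} states that a symmetric matrix plus an independent GOE matrix has on average at most $CN|J|$ eigenvalues in any interval $J$. Hence $\P_{v,x}(\|Y^{-1}\|_\op>N^2)\le C/N$. Also, with $\log_\eta t=\log\max(|t|,\eta)$,
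\begin{equation}\label{eq:wegner}
\tr\log_\eta Y\ge\log|\det Y|,\qquad\E_{v,x}\big[\tr\log_\eta Y-\log|\det Y|\big]\le C\eta N .
\end{equation}

By the Hoffman--Wielandt inequality, $\tr\log_\eta$ is $\sqrt N/\eta$-Lipschitz for the Frobenius norm. So $\tr\log_\eta Y$ is a $C/\eta$-Lipschitz function of $g$. By Gaussian concentration, its variance and the logarithm of its centered exponential moment are both at most $C/\eta^2$.

We now compute its mean. Let $X=(p-1)Tv^{p-2}$ with $T$ unconditioned. In the coupling (a), the matrices $Y\oplus0$ and $X-x$ differ by at most $C(\|S\|_F+|Tv^{p-1}|+|x|)$ in Frobenius norm, and this quantity has bounded mean. Thus
\[
\E_{v,x}\tr\log_\eta Y=\E\tr\log_\eta(X-x)+O_\eta(\sqrt N).
\]
We use the following bound from \cite[Section 2.2]{BBvH}. If a symmetric Gaussian matrix $X$ has mean $A$ and self-energy $\cS$, and the covariance of its entries has operator norm $w$, then
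\[
\Big|\frac1N\E\tr(z-X)^{-1}-\int\frac{\mu[A,\cS](dt)}{z-t}\Big|\le\frac{Cw\,\|\cS(I)\|_\op}{(\im z)^5}.
\]
Here $w\le C/N$. The mean spectral measure of $X$ and the measure $\mu_v$ both have bounded second moments. So along any sequence of models and vectors $v$, they have the same subsequential weak limits, and $\log_\eta(\cdot-x)$ is uniformly integrable for both. Since $\mu_v$ has bounded density, we obtain, uniformly,
\[
\tfrac1N\E_{v,x}\tr\log_\eta Y=\cL_x(v)+O(\eta)+o(1).
\]
Take $\eta$ small. Then (b) follows from the first part of \eqref{eq:wegner} and the exponential moment bound. Part (c) follows from the second part of \eqref{eq:wegner}, Markov's inequality and the variance bound.
\end{proof}

\subsection{Polynomial approximation.}

The next definition isolates what Assumption \ref{a:upper} provides.

\begin{defn}
Let $V_k(v)$ be the linear map $b\mapsto b\otimes v^{\otimes k}$ from $\R^N$ to $(\R^N)^{\otimes(k+1)}$. A \emph{bounded form} is a sum of a bounded number of matrix-valued functions
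\[
B(v)=V_k(v)^T\,\mathbf B\,V_l(v),
\]
where the linear map $\mathbf B$ does not depend on $v$, and $k$, $l$ and $\|\mathbf B\|_\op$ are bounded independently of $N$.
\end{defn}

\begin{lem}\label{lem:forms}
\leavevmode
\begin{enumerate}
\item[(i)] Constant matrices of bounded operator norm, $A(v)$ and $\Lambda(v)$ are bounded forms. If $B$ and $B'$ are bounded forms, then so are $B(v)B'(v)$ and $\cS_v(B(v))$.
\item[(ii)] If $B$ is a bounded form, then $\|B(v)\|_\op\le C(1+|v|)^C$. Moreover, each of the $3$-tensors
\[
\nabla B(v),\qquad\nabla^2\big(B(v)v\big),\qquad\nabla^3\ip{v,B(v)v},\qquad\nabla^3\big(\tfrac1N\tr B(v)\big)
\]
has Frobenius norm at most $C\sqrt N(1+|v|)^C$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\mathbf T_i:(\R^N)^{\otimes(p-1)}\to\R^N$ be the flattening of $T_i$. Then
\[
T_iv^{p-2}=\mathbf T_iV_{p-2}=V_{p-2}^T\mathbf T_i^T .
\]
Assumption \ref{a:upper} gives $\|\mathbf T_0\|_\op\le K$, which handles $A$. Next, $\Lambda=V_{p-1}^T\mathbf CV_{p-1}$, where $\mathbf C$ is $N$ times the covariance operator of $T$ and has norm at most $K$.

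For a product, let $\mathbf B$ and $\mathbf B'$ share the first tensor factor and act on separate copies of the remaining factors. Extend each by the identity on the factors belonging to the other. Their composition represents $B(v)B'(v)$, and its norm is at most $\|\mathbf B\|_\op\|\mathbf B'\|_\op$.

With the same convention, $\cS_v(B(v))$ is represented by $(p-1)^2\sum_i\mathbf T_i^T\mathbf B\mathbf T_i$. By Cauchy--Schwarz, this has norm at most $(p-1)^2\|\mathbf B\|_\op\|\sum_i\mathbf T_i^T\mathbf T_i\|_\op$. The last factor is at most $K$, because for every unit $(p-1)$-tensor $z$,
\[
\sum_i|\mathbf T_iz|^2=\sum_{a=1}^N\Var\ip{T,e_a\otimes z}\le K .
\]

(ii) The first bound is immediate. Each of the first three tensors is a bounded sum of terms obtained from $\mathbf B$ by contracting all but three indices with $v$. View such a term as a matrix from its free input indices to its free output indices. Its operator norm is at most $C(1+|v|)^C$. One of the two sides has at most one free index, so its rank is at most $N$. The Frobenius bound follows. For the fourth tensor, apply the same argument to $\ip{e_a,B(v)e_a}$ and average over $a$.
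\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:poly}]
Write $r_x(v)=B_x(v)v$, where $B_x(v)=T_0v^{p-2}-x$ is a bounded form. Choose polynomials $P_1$ and $P_2$ that approximate $1/t$ and $\log t$ uniformly on $[c_0,K]$.

The measures $\mu_v$ have uniformly bounded densities and supports. So we may first replace $\log|t-x|$ by $\log_\eta(t-x)$, and then replace the latter by a polynomial $\sum_k\alpha_kt^k$ whose degree and coefficients are bounded for $|x|\le R$. Let $Q_k(v)$ be given by \eqref{eq:moments} for the pair $(A(v),\cS_v)$, and set
\[
F(v)=-\frac12\ip{v,B_x(v)P_1(\Lambda(v))B_x(v)v}-\frac1{2N}\tr P_2(\Lambda(v))+\sum_k\frac{\alpha_k}N\tr Q_k(v).
\]
If the approximations are good enough, then $|F-\Psi_x|\le\eps$ on the sphere, by \eqref{eq:flat}. Every matrix in this display is a bounded form by Lemma \ref{lem:forms}(i). Part (ii) of that lemma gives the required bounds.
\end{proof}

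\subsection{Gaussian averages.}

\begin{proof}[Proof of Lemma \ref{lem:average}]
We have $\E|\xi|^2=1$, and $|\xi|$ is a $\sqrt{\log N/N}$-Lipschitz function of a standard Gaussian vector. Therefore
\begin{equation}\label{eq:norm}
|\xi|\to1\quad\text{in every }L^k,\text{ uniformly on }\cG_N .
\end{equation}
Let $B$ be a bounded form. Its summands are homogeneous, so $\|B(\xi)-B(\hat\xi)\|_\op\to0$ in every $L^k$. The Gaussian Poincar\'e inequality and Lemma \ref{lem:forms}(ii) give $\E\|B(\xi)-\E B(\xi)\|_F^2\le C\log N$. Together, these show that
\begin{equation}\label{eq:conc}
\E\|B(\hat\xi)-\E B(\xi)\|_F^2=o(N).
\end{equation}

\emph{The first claim.} Both $\Lambda(\hat\xi)$ and $\bar\Lambda$ are at least $c_0I$. So their log-determinants differ by at most $C\sqrt N\|\Lambda(\hat\xi)-\bar\Lambda\|_F$, and \eqref{eq:conc} applies.

\emph{The second claim.} Let $\bar Q_k$ be given by \eqref{eq:moments} for the pair $(\E A(\xi),\E\cS_\xi)$. We show by induction that
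\[
\E\|Q_k(\hat\xi)-\bar Q_k\|_F^2=o(N).
\]
All factors in \eqref{eq:moments} are bounded in operator norm, and $\|\cS_v(B)\|_F\le\|\cS_v(I)\|_\op\|B\|_F$ by Cauchy--Schwarz. So in the recursion for $Q_k(\hat\xi)$ we may replace each earlier $Q_j(\hat\xi)$ by $\bar Q_j$. It then suffices to apply \eqref{eq:conc} to the bounded forms $A(v)$ and $\cS_v(\bar Q_j)$.

Thus each moment of $\mu_{\hat\xi}$ differs from that of $\bar\mu$ by $o(1)$ in $L^2$. Both measures have bounded density and bounded support, so the claim follows by polynomial approximation.

\emph{The third claim.} For a random vector $b$, write
\[
\mathcal Q(b)=\E\big[\ip{b,r_x(\xi)}-\tfrac12\ip{b,\Lambda(\xi)b}\big].
\]
Let $\hat{\mathcal Q}(b)$ be the same expression with $r_x(\hat\xi)$ and $\Lambda(\hat\xi)$. If $b$ is affine in $\xi$, then $\E|b|^4\le3(\E|b|^2)^2$, so that
\[
|\mathcal Q(b)-\hat{\mathcal Q}(b)|\le o(1)(1+\E|b|^2).
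\]
Also $\hat{\mathcal Q}(b)\le C-\frac{c_0}4\E|b|^2$ by \eqref{eq:flat}. Hence $\cE_x$ equals the supremum of $\hat{\mathcal Q}$ over affine $b$, up to $o(1)$.

Over all $b\in L^2$, the maximizer of $\hat{\mathcal Q}$ is $b_*=\Lambda(\hat\xi)^{-1}r_x(\hat\xi)$. The maximum $\hat{\mathcal Q}(b_*)$ is the left side of the claim, and
\[
0\le\hat{\mathcal Q}(b_*)-\hat{\mathcal Q}(b)\le\tfrac K2\,\E|b-b_*|^2 .
\]
So it is enough to approximate $b_*$ in $L^2$ by an affine function of $\xi$.

Choose a polynomial $P_1$ within $\eps$ of $1/t$ on $[c_0,K]$, and put $b_1(v)=P_1(\Lambda(v))B_x(v)v$. Then $\E|b_1(\xi)-b_*|^2\le C\eps^2+o(1)$. Let $b$ be the orthogonal projection of $b_1(\xi)$ onto the affine functions of $\xi$. Expanding in Hermite polynomials and using Lemma \ref{lem:forms}(ii), we get
\[
\E|b_1(\xi)-b|^2\le\frac12\Big(\frac{\log N}N\Big)^2\E\|\nabla^2b_1(\xi)\|_F^2\le C_\eps\frac{\log^2N}N .
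\]
Letting $N\to\infty$ and then $\eps\downarrow0$ completes the proof.
\end{proof}

\section{Proof of the variational principle}\label{sec:gvp}

\subsection{Outline of the proof.}

Constants in this section may depend on $q$. We use an elementary fact. If $P$ is a polynomial map of degree at most $q$ from $\R^N$ to a normed space, and $\|P\|\le1$ on the unit ball, then
\begin{equation}\label{eq:markov}
\|\partial_{w_1}\cdots\partial_{w_j}P(v)\|\le C(1+|v|)^q\,|w_1|\cdots|w_j|\qquad(j\ge0,\ v\in\R^N).
\end{equation}
Indeed, the homogeneous parts of $P$ are recovered by Lagrange interpolation along rays, and their multilinear forms by polarization. Neither step involves the dimension.

Write $\kappa=\kappa_N$. On real polynomials of degree at most $q$, define the norm
\[
[F]=\sup_{|v|\le1}|F(v)|+\frac1{\kappa N}\sup_{|v|\le1}\|\nabla^3F(v)\|_F .
\]
Applying \eqref{eq:markov} to $F$ and to $\nabla^3F$ gives two stability properties. First, the homogeneous parts of $F$ about any point of the unit ball have norm at most $C[F]$. Second, diagonalizing $M$ shows that
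\begin{equation}\label{eq:laplace}
\big[\tfrac1N\tr(M\nabla^2F)\big]\le C[F]\qquad\text{whenever }M\ge0\text{ and }\tr M\le N .
\end{equation}

\begin{prop}[Wick's formula after conditioning]\label{prop:wick}
Let $v$ be any random vector in the unit ball of $\R^N$, and let $0<\delta<1$. There is a random variable $O$ with $I(v;O)\le\delta N/2$ and the following property. Let $\pi$ be the law of $v$ given $O$, with mean $m$ and covariance $M/N$. Let $\gamma_\pi$ be the Gaussian law with the same mean and covariance. Then
\[
\E\|M\|_F^2\le\frac N\delta,\qquad
\E\sup_{[F]\le1}\Big|\int F\,d\pi-\int F\,d\gamma_\pi\Big|\le C\sqrt\delta+C_\delta\kappa .
\]
\end{prop}

We first show that this implies the theorem.

\begin{proof}[Proof of Theorem \ref{thm:gvp}]
By \eqref{eq:norm} and \eqref{eq:markov}, we have $\E F(\hat\xi)=\E F(\xi)+o(1)$ uniformly on $\cG_N$. Let $\phi$ denote the supremum in the statement. Taking $(m,M)=(0,I)$ shows that $\phi\ge-C$. Let $\gamma_0$ be the centered Gaussian law with covariance $I/N$.

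\emph{Lower bound.} For $(m,M)\in\cG_N$, the law of $\xi$ has relative entropy $-\frac12\log\det M$ with respect to $\gamma_0$. Radial projection maps $\gamma_0$ to $\sigma$ and does not increase relative entropy. The Gibbs variational principle therefore gives
\[
\log\int e^{NF}d\sigma\ge N\,\E F(\hat\xi)+\tfrac12\log\det M .
\]

\emph{Upper bound.} Let $v$ have the law $\nu$ proportional to $e^{NF}\sigma$, and apply Proposition \ref{prop:wick}. Since $\E D(\pi|\sigma)=D(\nu|\sigma)+I(v;O)$,
\begin{equation}\label{eq:gibbs}
\frac1N\log\int e^{NF}d\sigma=\int F\,d\nu-\frac{D(\nu|\sigma)}N\le\E\Big[\int F\,d\pi-\frac{D(\pi|\sigma)}N\Big]+\frac\delta2 .
\end{equation}

We bound $D(\pi|\sigma)$ from below. Multiply a sample from $\pi$ by an independent radius $\varrho$, distributed as the norm of a sample from $\gamma_0$. The product has relative entropy $D(\pi|\sigma)$ with respect to $\gamma_0$. Its mean square norm is $1$, and its covariance is $M/N+\Var(\varrho)\,mm^T$, where $\Var(\varrho)\le1/N$. Gaussians maximize entropy at fixed covariance, so
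\[
D(\pi|\sigma)\ge-\tfrac12\log\det\widetilde M,\qquad\text{where }\widetilde M=M+mm^T .
\]

Next we replace $(m,\widetilde M)$ by an element of $\cG_N$. Put $\ell=\log N$. The event $\|M\|_F^2>N\sqrt\ell$ has probability $o(1)$, and the bracket in \eqref{eq:gibbs} is always at most $K$. So we may work outside this event. Let $M_1$ be obtained from $\widetilde M$ by lowering to $\ell/2$ every eigenvalue above $\ell/2$. Then, for large $N$,
\[
0\le\log\det\widetilde M-\log\det M_1\le\tr(\widetilde M-M_1)\le2\|\widetilde M\|_F^2/\ell=o(N).
\]
Hence $\vartheta=(|m|^2+\frac1N\tr M_1)^{-1/2}=1+o(1)$, and $(\vartheta m,\vartheta^2M_1)\in\cG_N$.

The Gaussian vector $\xi$ attached to this pair can be coupled with a sample from $\gamma_\pi$ at distance $o(1)$ in $L^2$. To see this, pass from $M$ to $\widetilde M$ to $M_1$ by independent Gaussian summands, and then rescale. By \eqref{eq:markov}, $\int F\,d\gamma_\pi=\E F(\xi)+o(1)$, and therefore
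\[
\int F\,d\gamma_\pi-\frac{D(\pi|\sigma)}N\le\phi+o(1).
\]
Since $[F]\le K+1$, Proposition \ref{prop:wick} now bounds \eqref{eq:gibbs} by $\phi+C\sqrt\delta+o(1)$. Let $\delta\downarrow0$.
\end{proof}

\subsection{Wick's formula after conditioning.}

Two weak Gaussian observations of $v$ will do the work. The first determines the Hessian of $F$ at $v$. Once this is known, the second determines the rest of the gradient. So $\nabla F$ is almost affine under the conditional law, and this is what Gaussian integration by parts requires.

\begin{proof}[Proof of Proposition \ref{prop:wick}]
Let $O_s=s\sqrt N\,v+\beta_s$, where $\beta$ is an independent standard Brownian motion in $\R^N$. Let $\cF_s$ be the filtration of this process, and write $\E_s=\E[\,\cdot\,|\cF_s]$. The law $\pi_s$ of $v$ given $\cF_s$ depends only on $O_s$. Denote its mean by $m_s$ and its covariance by $M_s/N$, so that $\tr M_s\le N$.

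We use two standard facts \cite{Eld20,EM}. First, $I(v;O_s)\le sN/2$. Second, $d(\sqrt N\,m_s)=M_s\,d\beta_s'$ for an $\cF_s$-Brownian motion $\beta'$, which implies
\begin{equation}\label{eq:budget}
\int_0^\infty\E\|M_s\|_F^2\,ds\le N .
\end{equation}
We take $O=(s,O_s)$, with $s$ independent and uniform on $[0,\delta]$. The bounds on $I(v;O)$ and on $\E\|M\|_F^2$ follow at once. Put $\tau=\delta^4$ and $t=s+2\tau$.

\medskip\noindent\emph{Step 1: Reduction to integration by parts.} Define
\[
\mathrm{def}(\pi)=\sup_{[F]\le1}\Big|\int\Big(\ip{\nabla F(u),u-m}-\tfrac1N\tr\big(M\nabla^2F(u)\big)\Big)\pi(du)\Big| .
\]
The integral vanishes if $\pi$ is replaced by $\gamma_\pi$. Suppose that $F$ is homogeneous of degree $k\ge1$ in $u-m$. Then $\ip{\nabla F,u-m}=kF$, so
\[
k\Big|\int F\,d(\pi-\gamma_\pi)\Big|\le[F]\,\mathrm{def}(\pi)+\Big|\int\tfrac1N\tr(M\nabla^2F)\,d(\pi-\gamma_\pi)\Big| .
\]
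By \eqref{eq:laplace} and induction on the degree, the supremum in the proposition is at most $C\,\mathrm{def}(\pi)$. It remains to bound $\E\,\mathrm{def}(\pi_s)$.

\medskip\noindent\emph{Step 2: The gradient is almost affine.} Condition on $s$ and $\cF_s$, and fix $F$ with $[F]\le1$. For $j=1,2$, let
\[
y_j=\frac{O_{s+j\tau}-O_{s+(j-1)\tau}}{\tau\sqrt N}=v+\frac{G_j}{\sqrt{\tau N}} .
\]
Here $G_1$ and $G_2$ are standard Gaussian vectors, independent of each other, of $v$ and of $\cF_s$.

Let $\widetilde F=\exp(-\frac{\Delta}{2\tau N})F$, where $\Delta$ is the Laplacian. The series is finite, and \eqref{eq:laplace} with $M=I$ gives $[\widetilde F]\le C_\tau$. Given $v$, the mean of $\widetilde F(y_j)$ is $F(v)$, and the same holds for all derivatives. Define the $\cF_t$-measurable estimators
\[
\widehat H=\nabla^2\widetilde F(y_1),\qquad\hat a=\nabla\widetilde F(y_2)-\widehat Hy_2 .
\]
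The Poincar\'e inequality in $G_1$, together with \eqref{eq:markov}, gives
\begin{equation}\label{eq:hess}
\E_s\|\widehat H-\nabla^2F(v)\|_F^2\le\frac1{\tau N}\E_s\|\nabla^3\widetilde F(y_1)\|_F^2\le C_\tau\kappa^2N .
\end{equation}
The same bound holds with $\nabla^2\widetilde F(y_2)$ in place of $\widehat H$. Given $(v,y_1)$, the mean of $\hat a$ is $\nabla F(v)-\widehat Hv$. So the Poincar\'e inequality in $G_2$ gives
\begin{equation}\label{eq:grad}
\E_s|\nabla F(v)-\hat a-\widehat Hv|^2\le\frac1{\tau N}\E_s\|\nabla^2\widetilde F(y_2)-\widehat H\|_F^2\le C_\tau\kappa^2 .
\end{equation}

Since $\hat a$ and $\widehat H$ are $\cF_t$-measurable, we have $\E_t\ip{\hat a+\widehat Hv,v-m_t}=\frac1N\tr(\widehat HM_t)$. Combining this with \eqref{eq:grad} and $|v-m_t|\le2$, we get
\[
\E_s\ip{\nabla F(v),v-m_s}=\E_s\ip{\nabla F(v),m_t-m_s}+\tfrac1N\E_s\tr(\widehat HM_t)+O(C_\tau\kappa).
\]
In the trace, we replace $\widehat H$ by $\nabla^2F(v)$ using \eqref{eq:hess}, and then replace $M_t$ by $M_s$. By \eqref{eq:markov}, both $|\nabla F(v)|$ and $\|\nabla^2F(v)\|_\op$ are at most $C$. The resulting bound does not depend on $F$, so
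\begin{equation}\label{eq:def}
\mathrm{def}(\pi_s)\le C\,\E_s|m_t-m_s|+\frac CN\E_s\|M_t-M_s\|_*+C_\tau\kappa\Big(1+\big(\tfrac1N\E_s\|M_t\|_F^2\big)^{1/2}\Big).
\end{equation}

\medskip\noindent\emph{Step 3: The mean and covariance hardly move.} Put
\[
X=M_t-M_s,\qquad Q=I+M_s,\qquad X'=Q^{-1/2}XQ^{-1/2}.
\]
Write $X_-$ and $X'_-$ for the negative parts, which are positive semidefinite. The law of total covariance gives
\[
\E_sX=-N\,\E_s(m_t-m_s)(m_t-m_s)^T\le0 .
\]
Since $-\tr X\le\tr X_-$ and $\|X\|_*=\tr X+2\tr X_-$, it follows that
\begin{equation}\label{eq:negative}
N\,\E|m_t-m_s|^2\le\E\tr X_-,\qquad\E\|X\|_*\le2\,\E\tr X_- .
\end{equation}
Moreover $X\ge-Q^{1/2}X'_-Q^{1/2}$, so that $\tr X_-\le\tr(QX'_-)\le\|Q\|_F\|X'_-\|_F$.

The eigenvalues of $X'$ exceed $-1$. The function $u-\log(1+u)$ is nonnegative, and it is at least $u^2/2$ on $(-1,0]$. Using $\E_s\tr X'\le0$, we obtain
\[
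\tfrac12\E_s\|X'_-\|_F^2\le\E_s\big[\tr X'-\log\det(I+X')\big]\le\log\det(I+M_s)-\E_s\log\det(I+M_t).
\]
The function $u\mapsto\E\log\det(I+M_u)$ takes values in $[0,N]$. Averaging over $s\in[0,\delta]$, the right side telescopes, and we find $\E\|X'_-\|_F^2\le4\tau N/\delta$. By \eqref{eq:budget}, we also have $\E\|Q\|_F^2\le4N/\delta$ and $\E\|M_t\|_F^2\le N/\delta$. Cauchy--Schwarz now gives
\[
\E\tr X_-\le4N\sqrt\tau/\delta=4\delta N .
\]
Inserting this into \eqref{eq:negative} and \eqref{eq:def} yields $\E\,\mathrm{def}(\pi_s)\le C\sqrt\delta+C_\delta\kappa$.
\end{proof}

\section{From mean densities to probabilities}\label{sec:prob}

Under Assumption \ref{a:upper}, we have $\Var(Tv^p-Tu^p)\le Kp^2|v-u|^2/N$ for unit vectors $u,v$. The Sudakov--Fernique inequality and Gaussian concentration then give
\begin{equation}\label{eq:tight}
\E\|T\|\le C,\qquad\P(\|T\|>\E\|T\|+t)\le e^{-Nt^2/(2K)} .
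\end{equation}

\subsection{Matrices.}

\begin{proof}[Proof of Theorem \ref{thm:matrix}]
Almost surely the spectrum is simple, so there are $2N$ eigenpairs. The probability therefore lies between $\frac1{2N}\int_J\rho_N$ and $\int_J\rho_N$. Apply \eqref{eq:count}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:degenerate}]
Let $P_N(\delta)=\P(\dist(x,\spec T)\le\delta)$, and let $P'_N(\delta)$ be the same probability for $T+\delta^2W$. For small $\delta$, \eqref{eq:tight} gives $\P(\|\delta^2W\|>\delta/2)\le e^{-N/(16\delta^2)}$. By Weyl's inequality,
\[
P_N(\delta/2)-e^{-N/(16\delta^2)}\le P'_N(\delta)\le P_N(2\delta)+e^{-N/(16\delta^2)} .
\]
Theorem \ref{thm:matrix} applies to $T+\delta^2W$, with $c=\delta^4$. Let $N\to\infty$ and then $\delta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:covariance}]
Assumption \ref{a:upper} for $L_x$, with a larger constant, follows directly from the hypotheses. The Schur complement formula gives
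\[
L_x^{-1}=\begin{pmatrix}I\\\Xi U\end{pmatrix}(H-x)^{-1}\begin{pmatrix}I&U^T\Xi\end{pmatrix}-\begin{pmatrix}0&0\\0&\Xi\end{pmatrix},
\]
and $L_x$ is singular exactly when $H-x$ is. Hence
\[
\|(H-x)^{-1}\|_\op\le\|L_x^{-1}\|_\op\le(1+\|U\|_\op^2)\|(H-x)^{-1}\|_\op+1 .
\]
Thus $\dist(0,\spec L_x)\le\dist(x,\spec H)$. Conversely, if $\dist(0,\spec L_x)\le\delta\le\frac12$ and $\|U\|_\op\le b$, then $\dist(x,\spec H)\le2(1+b^2)\delta$. The norm $\|U\|_\op\le\|L_x\|$ is exponentially tight by \eqref{eq:tight}. Let $N\to\infty$, then $\delta\downarrow0$, then $b\to\infty$. The factor $1+\alpha$ is the limiting ratio of the dimensions.
\end{proof}

\subsection{Tensors.}

Call an eigenpair $(v,\lambda)$ \emph{regular} if its Hessian $Y$ satisfies $\|Y^{-1}\|_\op\le N^2$. The next lemma is deterministic. It says that a perturbation of bounded Frobenius norm creates only polynomially many large regular eigenvalues.

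\begin{lem}\label{lem:few}
Fix $C_1,R',\eps>0$. Let $T=S+T'$ be a sum of symmetric tensors with $\|S\|_F\le C_1$ and $\|T'\|\le C_1$. Then $T$ has at most $N^C$ regular eigenpairs with $(p-1)\|T'\|+\eps/2\le\lambda\le R'$.
\end{lem}

\begin{proof}
Put $\eta=\eps/(4p)$. The quadratic form $w\mapsto\|Sw\|_F^2$ on $\R^N$ has trace $\|S\|_F^2$. So there is a subspace $V$ of dimension $k\le C_1^2/\eta^2$ such that $\|Sw\|_F\le\eta|w|$ for all $w\perp V$. Let $\Pi$ be the orthogonal projection onto $V$.

Take two distinct eigenpairs $(v,\lambda)$ and $(u,\lambda')$ as in the statement. We have
\[
\lambda(v-u)=Tv^{p-1}-Tu^{p-1}-(\lambda-\lambda')u .
\]
Projecting onto $V^\perp$ and telescoping the tensor powers gives
\[
\lambda|(I-\Pi)(v-u)|\le(p-1)(\|T'\|+\eta)|v-u|+|\lambda-\lambda'| .
\]
Since $(p-1)(\|T'\|+\eta)\le\lambda-\eps/4$, it follows that
\begin{equation}\label{eq:project}
\tfrac\eps4|v-u|\le R'|\Pi(v-u)|+|\lambda-\lambda'| .
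\end{equation}

We next bound $|v-u|$ from below. Suppose that $w=u-v$ has $|w|\le1$, and let $w^\perp$ be its projection onto $v^\perp$. Then
\[
w=w^\perp-\tfrac12|w|^2v,\qquad|w^\perp|\ge\tfrac12|w|,\qquad|\lambda-\lambda'|\le p\|T\||w| .
\]
Expand $Tu^{p-1}=\lambda'u$ about $v$ and project onto $v^\perp$. Since $\|T\|\le2C_1$, this gives $|Yw^\perp|\le C|w|^2$. Regularity then forces $|w|\ge N^{-2}/C$.

By \eqref{eq:project}, the points $(\Pi v,\lambda)$ are therefore $N^{-2}/C$-separated. They lie in a bounded subset of a space of dimension $k+1$, so there are at most $(CN^2)^{k+1}$ of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tensor}]
By Theorem \ref{thm:main} and \eqref{eq:tight}, we can fix $R'\ge R+1$ such that, for large $N$, both $\sup_{y\ge R'}\Theta_N(y)$ and $\frac1N\log\P(\|T\|>R')$ are smaller than $\min_{[-R,R]}\Theta_N$. Put $J=[x,R']$, so that $\max_J\Theta_N=\sup_{y\ge x}\Theta_N(y)$. Since $\lambda_{\max}(T)$ is an eigenvalue,
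\[
\P(\lambda_{\max}(T)\ge x)\le\int_J\rho_N+\P(\|T\|>R').
\]
The upper bound follows from \eqref{eq:count}.

Now let $x\ge(p-1)\E\|T\|+\eps$. Let $\mathcal O$ be the compact set of tensors that can be written as $S+T'$, with
\[
\|S\|_F\le C_1,\qquad\|T'\|\le\E\|T\|+\eps/(2p).
\]
By Lemma \ref{lem:det}(a) and \eqref{eq:tight}, we can choose $C_1$ so large that $\P_{v,y}(\mathcal O)\ge3/4$ for all unit $v$, all $y\in J$ and all large $N$.

Let $\mathcal N$ be the number of regular eigenpairs with eigenvalue in $J$, multiplied by the indicator of $\{T\in\mathcal O\}$. Apply \eqref{eq:KR} with the corresponding weight. By Lemma \ref{lem:det}(c), \eqref{eq:rho} and Theorem \ref{thm:main},
\[
\E\mathcal N\ge e^{N/2-o(N)}\int_J\int e^{N\Psi_y(v)}\,\sigma(dv)\,dy=\exp\big(N\max_J\Theta_N-o(N)\big).
\]
On the other hand, $\mathcal N\le N^C$ by Lemma \ref{lem:few}. Therefore
\[
\P(\lambda_{\max}(T)\ge x)\ge\P(\mathcal N\ge1)\ge N^{-C}\,\E\mathcal N,
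\]
which is the matching lower bound.
\end{proof}

\begin{thebibliography}{APSSS17}\small

\bibitem[AB\v C13]{ABC} A. Auffinger, G. Ben Arous and J. \v Cern\'y. Random matrices and complexity of spin glasses. \emph{Comm. Pure Appl. Math.} 66, 2013.

\bibitem[AEK19]{AEK} O. Ajanki, L. Erd\H os and T. Kr\"uger. Stability of the matrix Dyson equation and random matrices with correlations. \emph{Probab. Theory Related Fields} 173, 2019.

\bibitem[APSSS17]{APSSS} M. Aizenman, R. Peled, J. Schenker, M. Shamis and S. Sodin. Matrix regularizing effects of Gaussian perturbations. \emph{Commun. Contemp. Math.} 19, 2017.

\bibitem[Aug21]{Aug} F. Augeri. A transportation approach to the mean-field approximation. \emph{Probab. Theory Related Fields} 180, 2021.

\bibitem[AW09]{AW} J.-M. Aza\"is and M. Wschebor. \emph{Level Sets and Extrema of Random Processes and Fields.} Wiley, 2009.

\bibitem[BBM22]{BBM22} G. Ben Arous, P. Bourgade and B. McKenna. Exponential growth of random determinants beyond invariance. \emph{Probab. Math. Phys.} 3, 2022.

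\bibitem[BBM24]{BBM24} G. Ben Arous, P. Bourgade and B. McKenna. Landscape complexity beyond invariance and the elastic manifold. \emph{Comm. Pure Appl. Math.} 77, 2024.

\bibitem[BBvH23]{BBvH} A. Bandeira, M. Boedihardjo and R. van Handel. Matrix concentration inequalities and free probability. \emph{Invent. Math.} 234, 2023.

\bibitem[BDG01]{BDG} G. Ben Arous, A. Dembo and A. Guionnet. Aging of spherical spin glasses. \emph{Probab. Theory Related Fields} 120, 2001.

\bibitem[BMMN19]{BMMN} G. Ben Arous, S. Mei, A. Montanari and M. Nica. The landscape of the spiked tensor model. \emph{Comm. Pure Appl. Math.} 72, 2019.

\bibitem[CD16]{CD} S. Chatterjee and A. Dembo. Nonlinear large deviations. \emph{Adv. Math.} 299, 2016.

\bibitem[CDG23]{CDG} N. Cook, R. Ducatez and A. Guionnet. Full large deviation principles for the largest eigenvalue of sub-Gaussian Wigner matrices. arXiv:2302.14823.

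\bibitem[DGH24]{DGH} R. Ducatez, A. Guionnet and J. Husson. Large deviation principle for the largest eigenvalue of random matrices with a variance profile. arXiv:2403.05413.

\bibitem[Eld18]{Eld18} R. Eldan. Gaussian-width gradient complexity, reverse log-Sobolev inequalities and nonlinear large deviations. \emph{Geom. Funct. Anal.} 28, 2018.

\bibitem[Eld20]{Eld20} R. Eldan. Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. \emph{Probab. Theory Related Fields} 176, 2020.

\bibitem[EM22]{EM} A. El Alaoui and A. Montanari. An information-theoretic view of stochastic localization. \emph{IEEE Trans. Inform. Theory} 68, 2022.

\bibitem[Fyo04]{Fyo04} Y. Fyodorov. Complexity of random energy landscapes, glass transition, and absolute value of the spectral determinant of random matrices. \emph{Phys. Rev. Lett.} 92, 2004.

\bibitem[Fyo25]{Fyo25} Y. Fyodorov. Kac--Rice inspired approach to non-Hermitian random matrices. arXiv:2506.21058.

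\bibitem[GH20]{GH} A. Guionnet and J. Husson. Large deviations for the largest eigenvalue of Rademacher matrices. \emph{Ann. Probab.} 48, 2020.

\bibitem[GHR25]{GHR25} A. Guionnet, J. Husson and J. Reker. LDP for the largest eigenvalue of Kronecker random matrices. arXiv:2512.15953.

\bibitem[GHR26]{GHR26} A. Guionnet, J. Husson and J. Reker. Large deviations for the largest eigenvalue of a polynomial in Gaussian matrices. arXiv:2610.25353.

\bibitem[GM20]{GM} A. Guionnet and M. Ma\"ida. Large deviations for the largest eigenvalue of the sum of two random matrices. \emph{Electron. J. Probab.} 25, 2020.

\bibitem[HM23]{HM} J. Husson and B. McKenna. Large deviations for the largest eigenvalue of generalized sample covariance matrices. arXiv:2302.02847.

\bibitem[HRS07]{HRS} J. W. Helton, R. Rashidi Far and R. Speicher. Operator-valued semicircular elements: solving a quadratic matrix equation with positivity constraints. \emph{Int. Math. Res. Not.}, 2007.

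\bibitem[HS23]{HS} B. Huang and M. Sellke. A constructive proof of the spherical Parisi formula. arXiv:2311.15495.

\bibitem[Hus22]{Hus} J. Husson. Large deviations for the largest eigenvalue of matrices with variance profiles. \emph{Electron. J. Probab.} 27, 2022.

\bibitem[Mai21]{Mai} A. Maillard. Large deviations of extreme eigenvalues of generalized sample covariance matrices. \emph{EPL} 133, 2021.

\bibitem[Mar63]{Mar} M. Marcus. The permanent analogue of the Hadamard determinant theorem. \emph{Bull. Amer. Math. Soc.} 69, 1963.

\bibitem[McK21]{McK21} B. McKenna. Large deviations for extreme eigenvalues of deformed Wigner random matrices. \emph{Electron. J. Probab.} 26, 2021.

\bibitem[McK24]{McK24} B. McKenna. Complexity of bipartite spherical spin glasses. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 60, 2024.

\bibitem[Pic23]{Pic} V. Piccolo. Topological complexity of spiked random polynomials and finite-rank spherical integrals. arXiv:2312.12323.

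\bibitem[Sub17]{Sub} E. Subag. The complexity of spherical $p$-spin models: a second moment approach. \emph{Ann. Probab.} 45, 2017.

\bibitem[Tal06]{Tal} M. Talagrand. Free energy of the spherical mean field model. \emph{Probab. Theory Related Fields} 134, 2006.

\end{thebibliography}
\end{document}
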